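# The abelian sandpile model with random long-range couplings: avalanche exponents below the upper critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the abelian sandpile with continuous heights and independent random couplings of order $\|x-y\|^{-d-\alpha}$, on $\mathbb Z$ and on Dyson's hierarchical lattice, for $d/2<\alpha<d$. For almost every realization of the couplings, adding a unit mass at the origin makes $x$ topple with probability of order $\|x\|^{\alpha-d}$. The area of the avalanche and its number of topplings both have tails of order $t^{-(1-\alpha/d)}$. Hence the avalanche exponent is $\tau=2-\alpha/d$. It takes every value between $1$ and the mean-field value $3/2$, and it equals $4/3$ on the three-dimensional hierarchical lattice with $\alpha=2$. The proof has two ingredients: (1) a comparison of the toppling numbers with a Green function rounded to integers; (2) a bound on the volume of waves, uniform in the couplings.

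## 1 Introduction

The abelian sandpile model [2, 7] is the basic example of self-organized criticality. Its avalanches are expected to have size at least $t$ with probability of order $t^{1-\tau}$, and a central problem is to determine $\tau$.

On the Bethe lattice $\tau=3/2$ [8]. Redig, Ruszel and Saada [23] began the study of the model on random graphs and asked when the power law survives the disorder. On their random binary tree, where missing branches act as sinks, it does not [24]. Without such sinks, the value $3/2$ persists on supercritical Galton–Watson trees [15]. Hutchcroft [12] proved it on $\mathbb Z^d$ for $d\ge5$ and on many other high-dimensional graphs.

Below the upper critical dimension much less is known. An avalanche is a sum of *waves*, whose statistics are those of a spanning forest [13, 16]. This gives upper bounds on avalanches. The difficulty is the lower bound, because large waves could be concentrated in a few very rare avalanches. The known lower bounds [4] use only the first or the last wave, and in low dimensions these are atypically small.

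On $\mathbb Z^3$, Li, Liu and Shiraishi [19] obtained the upper bound $t^{-1/3+o(1)}$. A matching lower bound was announced in an early version of [19], but to our knowledge it remains open (compare the account in [6]). On $\mathbb Z^2$, even the finiteness of avalanches was proved only recently [5]. Exponents other than $3/2$ are known for directed models [9], for some self-similar graphs [22], and for sources near the sink on diamond lattices [6].

Here we determine $\tau$ below the upper critical dimension for a symmetric toppling rule that is translation invariant in law. We use Gabrielov's version of the model [11, 14], which has real heights and real couplings. The couplings are random and decay like $\|x-y\|^{-d-\alpha}$, so the upper critical dimension should be $2\alpha$. For $d/2<\alpha<d$ we prove quenched bounds, matching up to constants, which give

$$\tau=2-\frac{\alpha}{d}.$$

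This covers $\mathbb Z$ with $1/2<\alpha<1$ and the hierarchical lattice in every dimension. Non-random couplings are included. As far as we know, it is the first proof of a non-mean-field avalanche exponent for a sandpile that is both undirected and translation invariant.

The value agrees with the prediction $\tau=2-\alpha/(d+\zeta)$ from the theory of depinning, with roughness exponent $\zeta=0$ for periodic pinning [17, 18]. We also show that the toppling probability is comparable to the Green function. In [14] it was suggested, for the nearest-neighbour model, that this should fail below the upper critical dimension. Finally, we show that the power law disappears at $\alpha=d$ on the hierarchical lattice.

If the added mass is infinitesimal, an avalanche is a single wave. We add a mass comparable to the toppling threshold, as in the usual sandpile, so many waves can occur. The key observation is that the response to a load $\Delta v$, with $v$ integer-valued, is exactly $v$. For the kernels considered here, a large multiple of the Green function can be rounded to integers at a small cost in $\ell^1$, and Dhar's formula controls the response to the rounding error. This argument does not reach the nearest-neighbour model; see Remark 6.1.

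Section 2 introduces the model. Section 3 contains the comparison and rounding lemmas, and Section 4 bounds the volume of waves. Section 5 constructs the integer-valued comparison function for random couplings. The main results are Theorems 6.1–6.3.

## 2 Abelian sandpile model with long-range couplings

### 2.1 The lattices and the random couplings

Let $\Gamma$ be one of the following abelian groups, with neutral element $o$.

- The *line* is $\Gamma=\mathbb Z$, with $d=1$ and $\|z\|=|z|$.
- The *hierarchical lattice* is $\Gamma=\bigoplus_{i\ge1}(\mathbb Z/L\mathbb Z)^d$, for integers $L\ge2$ and $d\ge1$. Here $\|o\|=0$ and $\|z\|=L^{\max\{i:\,z_i\ne0\}}$ otherwise.

We assume $d/2<\alpha<d$. On the hierarchical lattice we also allow $\alpha=d$ in Sections 2, 3 and 5, in the Appendix and in Theorem 6.3.

Write $B_r(x)=\{y:\|y-x\|\le r\}$ and $B_r=B_r(o)$, and let $\pi_r$ be the uniform probability on $B_r$. We use only that $|B_r|\asymp r^d$ for $r\ge1$, and that for some $\beta>\alpha$

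$$|B_r\setminus B_r(z)|\le C(\|z\|/r)^\beta|B_r|\qquad(r>0,\ z\in\Gamma).\tag{2.1}$$

On the line $\beta=1$. On the hierarchical lattice the balls $B_r$ are subgroups, so any $\beta$ works, and we take $\beta=\alpha+1$. Summing over dyadic shells gives

$$\sum_{z\ne o}\|z\|^{-d-\alpha}\min\{1,(\|z\|/R)^\beta\}\le CR^{-\alpha}\qquad(R>0).\tag{2.2}$$

Fix $K\ge1$. Couplings $J(x,y)=J(y,x)$, with $J(x,x)=0$, are *admissible* if

$$K^{-1}\|x-y\|^{-d-\alpha}\le J(x,y)\le K\|x-y\|^{-d-\alpha}\qquad(x\ne y).$$

Our *random couplings* are admissible, independent for distinct unordered pairs, and translation invariant in law. Expectation over them is denoted by $\mathbb E$. All constants depend only on $\Gamma$, $\alpha$ and $K$ unless stated otherwise.

Put $J(x,A)=\sum_{y\in A}J(x,y)$ and $J(x)=J(x,\Gamma)$, and define

$$\Delta f(x)=\sum_yJ(x,y)\big(f(x)-f(y)\big).$$

We will use the bump function $\phi_R(y)=|B_R\cap B_R(y)|/|B_R|$. It equals $1$ at $o$ and vanishes outside $B_{2R}$. By (2.1) and (2.2),

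$$|\phi_R(y+z)-\phi_R(y)|\le\min\{1,C(\|z\|/R)^\beta\},\qquad|\Delta\phi_R|\le CR^{-\alpha}.\tag{2.3}$$

### 2.2 Height configurations and legal topplings

Let $\Lambda\ni o$ be finite. The complement $\Lambda^c$ is the sink. Functions on $\Lambda$ are extended by zero, and $\Delta_\Lambda$ is the restriction of $\Delta$ to $\Lambda\times\Lambda$. We write $G_\Lambda=\Delta_\Lambda^{-1}$.

A configuration $\eta\in\mathbb R^\Lambda$ is *stable* if $\eta_x<J(x)$ for all $x$. A site with $\eta_x\ge J(x)$ can legally *topple*: it loses $J(x)$, and every other $y\in\Lambda$ gains $J(x,y)$. Each toppling sends mass $J(x,\Lambda^c)>0$ to the sink, so every sequence of legal topplings is finite.

### 2.3 Recurrent configurations, addition operators and stationary measure

The facts in this subsection are due to Dhar [7] and Gabrielov [11]. We include the short proofs.

A nonempty set $F\subset\Lambda$ is *forbidden* for $\eta$ if $\eta_x<J(x,F)$ for all $x\in F$. A configuration with no forbidden set is *allowed*. Equivalently, the sites can be ordered $x_1,\dots,x_m$ so that $\eta_{x_i}\ge J(x_i,\{x_{i+1},\dots,x_m\})$ for all $i$. The stable allowed configurations are called *recurrent*, and they form the set $\mathcal R_\Lambda$.

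**Lemma 2.1.**

1. Adding mass and toppling legally both preserve allowed configurations.
2. If $\eta$ is allowed, $v\in\mathbb Z^\Lambda$ and $\eta-\Delta_\Lambda v$ is stable, then $v\ge0$.
3. Each class of $\mathbb R^\Lambda/\Delta_\Lambda\mathbb Z^\Lambda$ contains exactly one element of $\mathcal R_\Lambda$. In particular $\mathcal R_\Lambda$ has volume $\det\Delta_\Lambda$.

*Proof.* 1. The claim is clear for additions. If $F$ is forbidden after a legal toppling at $x$, then $F\ne\{x\}$, and $F\setminus\{x\}$ was forbidden before the toppling.

2. Suppose that $\min v<0$, and let $F$ be the set of minimizers. For $x\in F$ we have $-\Delta_\Lambda v(x)\ge J(x,\Gamma\setminus F)$. Stability then gives $\eta_x<J(x,F)$, so $F$ is forbidden.

3. Uniqueness follows from 2. For existence, add a large integer multiple of the positive vector $\Delta_\Lambda\mathbf 1$ to obtain an allowed configuration, and stabilize it. ∎

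This proof applies to any finite network with symmetric couplings in which every site is coupled to the sink.

For $\eta\in\mathcal R_\Lambda$ and $f\in\mathbb R^\Lambda$, let $u(\eta,f)\in\mathbb Z^\Lambda$ be the unique vector such that

$$a_f\eta:=\eta+f-\Delta_\Lambda u(\eta,f)\in\mathcal R_\Lambda .$$

If $f\ge0$, then $u(\eta,f)\ge0$ counts the topplings caused by adding $f$. By uniqueness,

$$u(\eta,f+g)=u(\eta,f)+u(a_f\eta,g),\qquad u(\eta,\Delta_\Lambda v)=v\quad(v\in\mathbb Z^\Lambda).\tag{2.4}$$

In particular $u(\eta,f)$ is nondecreasing in $f$.

Let $\mu_\Lambda$ be normalized Lebesgue measure on $\mathcal R_\Lambda$. Each $a_f$ is a translation of the torus $\mathbb R^\Lambda/\Delta_\Lambda\mathbb Z^\Lambda$, so it preserves $\mu_\Lambda$. Thus $\mu_\Lambda$ is stationary for the sandpile dynamics, in which unit masses are added at random sites. Integrating the definition of $a_f$ gives *Dhar's formula*

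$$\int u(\eta,f)\,\mu_\Lambda(d\eta)=G_\Lambda f.\tag{2.5}$$

The *avalanche* and its *number of topplings* are

$$Av=\{x:u(\eta,\delta_o)(x)\ge1\},\qquad S=\sum_xu(\eta,\delta_o)(x).$$

Adding any other fixed mass amounts to rescaling $J$.

### 2.4 Waves

Collapse $\Lambda^c$ to one vertex. Choose a spanning forest with two trees, rooted at $o$ and at the sink, with probability proportional to the product of the couplings of its edges. Let $\mathfrak T$ be the vertex set of the tree of $o$. The next lemma is the correspondence of Ivashkevich, Ktitarev and Priezzhev [13], written for real couplings.

**Lemma 2.2.** There are sets $W_1(\eta),\dots,W_q(\eta)$, possibly empty, such that $u(\eta,\delta_o)=\sum_i\mathbf 1_{W_i}$ and, for every nonempty $A$,

$$\sum_i\mu_\Lambda(W_i=A)=G_\Lambda(o,o)\,P(\mathfrak T=A).$$

*Proof.* Add the unit mass in $q$ portions of size $\varepsilon=1/q\le J(o,\Lambda^c)$. Since $\varepsilon\delta_o\le\Delta_\Lambda\mathbf 1$, each portion makes every site topple at most once. Let $W_i$ be the set toppled by the $i$th portion. By stationarity all the $W_i$ have the same law.

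For $\eta\in\mathcal R_\Lambda$ and $A\ni o$, we have $W_1=A$ exactly when the following three conditions hold.

- (i) $\eta_o\ge J(o)-\varepsilon$.
- (ii) The set $A\setminus\{o\}$ has an ordering with $\eta_{x_i}+J(x_i,\{o,x_1,\dots,x_{i-1}\})\ge J(x_i)$ for all $i$.
- (iii) $\eta_x+J(x,A)<J(x)$ for all $x\in\Lambda\setminus A$.

Under (i) and (ii), no forbidden set meets $A$, as one sees by looking at its first element in the order $o,x_1,x_2,\dots$. So $\eta$ is allowed if and only if its restriction to $\Lambda\setminus A$ is allowed.

The event $\{W_1=A\}$ is therefore a product of three sets:

- $\eta_o$ lies in an interval of length $\varepsilon$;
- $(\eta_x-J(x,\Gamma\setminus A))_{x\in A\setminus\{o\}}$ is recurrent for the network $A$ with sink $o$;
- $\eta|_{\Lambda\setminus A}$ is recurrent for the network from which $A$ is deleted.

By Lemma 2.1 and the matrix-tree theorem, its volume is $\varepsilon$ times the total weight of the forests with $\mathfrak T=A$. The total weight of all the forests is $\det\Delta_{\Lambda\setminus\{o\}}=G_\Lambda(o,o)\det\Delta_\Lambda$. ∎

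### 2.5 The associated random walk

Let $X$ be the continuous-time walk with jump rates $J(x,y)$. Its transition kernel $p_t(x,y)$ is symmetric. The following estimates are of standard type (see [3]), and we prove them in the Appendix.

**Lemma 2.3.** For all admissible couplings:

- (a) $p_t(x,y)\le Ct^{-d/\alpha}$.
- (b) $P_x(X\text{ leaves }B_R(x)\text{ by time }t)\le CtR^{-\alpha}$.
- (c) $p_t(x,y)\ge ct^{-d/\alpha}$ whenever $t\ge1$ and $\|x-y\|\le t^{1/\alpha}$.
- (d) Every bounded function $h$ with $\Delta h=0$ is constant.

A path from $x$ to $y$ moves a distance at least $\|x-y\|/2$ during one half of $[0,t]$. So (a) and (b) give

$$p_t(x,y)\le Ct^{1-d/\alpha}\|x-y\|^{-\alpha}.\tag{2.6}$$

Suppose $\alpha<d<2\alpha$. Integrate (2.6) for $t\le\|x-y\|^\alpha$, and (a) for larger $t$. This gives

$$G_\Lambda(x,y)\le\int_0^\infty p_t(x,y)\,dt\le C(1+\|x-y\|)^{\alpha-d}.\tag{2.7}$$

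## 3 Integer-valued comparison functions

### 3.1 Comparison and rounding

The least action principle [10] bounds toppling numbers by exact integer supersolutions. The next lemma is an approximate version for subsolutions, in which errors are controlled by Dhar's formula.

**Lemma 3.1.** Let $v\in\mathbb Z^\Lambda$, let $n\ge1$ be an integer, and let $e\ge0$ satisfy $\Delta_\Lambda v\le n\delta_o+e$. Then for every $x$ with $v(x)\ge1$,

$$\mu_\Lambda(x\in Av)\ge\frac1n\left(1-\frac{G_\Lambda e(x)}{v(x)}\right).$$

*Proof.* By (2.4) and monotonicity,

$$v=u(\eta,\Delta_\Lambda v)\le u(\eta,n\delta_o)+u(a_{n\delta_o}\eta,e).$$

The last term is nonnegative and has mean $G_\Lambda e$. By Markov's inequality, $u(\eta,n\delta_o)(x)=0$ has probability at most $G_\Lambda e(x)/v(x)$. On the complementary event, $x$ topples in at least one of $n$ successive avalanches. Each of these has the law of $Av$. ∎

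For $w:\Gamma\to\mathbb R$ define

$$\mathsf Dw(y)=\sum_{z\ne o}\|z\|^{-d-\alpha}\min\{1,|w(y+z)-w(y)|\},\qquad[w]=\sum_y\mathsf Dw(y).$$

The *rounding cost* $[w]$ is subadditive. It does not increase when $w$ is composed with a $1$-Lipschitz map. It is at most $C|\operatorname{supp}w|$.

**Lemma 3.2.** Let $w\ge0$ be finitely supported, let $U$ be uniform on $[0,1)$, and put $v=\lfloor w+U\rfloor$. Then $v\ge0$, $|v-w|\le1$ and $\operatorname{supp}v\subset\operatorname{supp}w$. Moreover,

$$E|\Delta(v-w)(y)|\le2K\,\mathsf Dw(y)\qquad\text{for every }y.$$

*Proof.* The function $\psi=v-w$ takes values in $(U-1,U]$, so $|\psi(y)-\psi(y')|\le1$. Also $E|v(y)-v(y')|=|w(y)-w(y')|$, so $E|\psi(y)-\psi(y')|\le2|w(y)-w(y')|$. Multiply by $J(y,y')$ and sum over $y'$. ∎

### 3.2 The rounding cost of the averaged Green function

The averaged couplings $\bar J(x,y)=\mathbb EJ(x,y)$ are admissible and translation invariant. Let $\bar\Delta$ be their Laplacian, and let $\bar p_t$ be the law at time $t$ of their walk started at $o$. The next lemma uses the usual decomposition of a jump process into independent components.

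**Lemma 3.3.** There are random variables $\rho_t\ge1/2$ and $Z_t\in\Gamma$ such that

$$\bar p_t=E\big[\pi_{\rho_t}(\cdot-Z_t)\big],\qquad E\rho_t^{-s}\le C_s\,t^{-s/\alpha}\quad\text{for every }s>0.$$

Consequently,

$$\|\bar p_t(\cdot+z)-\bar p_t\|_1\le C(\|z\|t^{-1/\alpha})^\beta.\tag{3.1}$$

*Proof.* For some $c_0>0$ we have $\bar J(o,z)\ge c_0\sum_{j\ge0}2^{-j\alpha}\pi_{2^j}(z)$ for all $z\ne o$. The walk is thus a sum of independent compound Poisson processes. One of them is a remainder, and for each $j\ge0$ another makes jumps of law $\pi_{2^j}$ at rate $c_02^{-j\alpha}$.

Let $\rho_t$ be the largest $2^j$ whose process has jumped by time $t$, and put $\rho_t=1/2$ if there is none. Let $Z_t$ be the position at time $t$ with the first jump of that process removed. This gives the representation.

The moment bound follows from $P(\rho_t<2^j)\le\exp(-c_0t2^{-j\alpha})$. Then (3.1) follows from (2.1). ∎

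Put $\lambda=\alpha/(d+\alpha)$ and $\kappa=\lambda(1-\alpha/\beta)>0$.

**Proposition 3.1.** Let $1\le m\le T$ and $nT^{1-d/\alpha}\ge1$. Then

$$\left[n\int_m^T\bar p_t\,dt\right]\le\begin{cases}Cn\,(nT^{1-d/\alpha})^{-\kappa}&\text{if }\alpha<d,\\Cn^{1-\kappa}\log(2T)&\text{if }\alpha=d.\end{cases}$$

*Proof.* Fix $j$ with $1\le2^j\le T$. Put

$$\rho=2^{j/\alpha},\qquad k=n\rho^{\alpha-d}\ge1,\qquad w=n\int_{[2^j,2^{j+1}]\cap[m,T]}\bar p_t\,dt.$$

Note that $n2^j=k\rho^d$. By (3.1),

$$\sum_y|w(y+z)-w(y)|\le Ck\rho^d(\|z\|/\rho)^\beta.$$

By Lemma 2.3(b) with $R=\rho k^{1/(d+\alpha)}$,

$$\sum_y\min\{1,w(y)\}\le|B_R|+Ck\rho^d(\rho/R)^\alpha\le Ck^{1-\lambda}\rho^d.$$

With $\ell=\rho k^{-\lambda/\beta}$, these two bounds combine to give

$$\sum_y\min\{1,|w(y+z)-w(y)|\}\le Ck^{1-\lambda}\rho^d\min\{1,(\|z\|/\ell)^\beta\}.$$

By (2.2), $[w]\le Ck^{1-\lambda}\rho^d\ell^{-\alpha}=Cnk^{-\kappa}$. Now sum over $j$. For $\alpha<d$ the sum is geometric, and for $\alpha=d$ its terms are equal. ∎

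## 4 Waves: uniform estimates

In this section $\alpha<d<2\alpha$, and the couplings are arbitrary admissible ones.

We use Wilson's algorithm [20, Section 4.1] in the following form. Reveal the paths that join some sites to their roots in the forest of Section 2.4. Conditionally on these paths, the path from a new site, until it meets a revealed path or a root, is the loop-erasure of the walk stopped there.

The first lemma adapts the second moment argument of Lyons, Peres and Schramm [21] to a stopped walk and a finite time horizon.

**Lemma 4.1.** There are $M<\infty$ and $c_*>0$ with the following property. Let $r\ge1$, $y\in\Gamma$ and $\Lambda^c\subset N\subset\Gamma\setminus\{o\}$. Let $X$ start from a uniform point of $B_r(y)$, and let $\gamma$ be the loop-erasure of $X$ stopped on $N\cup\{o\}$. Let $Y$ be an independent walk from $y$. Then, with probability at least $c_*$, either $\gamma$ ends at $o$ or $Y$ visits $N\cup\gamma$ by time $Mr^\alpha$.

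*Proof.* Put $T=r^\alpha$ and

$$I=\int_0^T\!\!\int_0^T\mathbf 1\{X_s=Y_t\}\,ds\,dt.$$

By Lemma 2.3(c), $EI\ge cT^{2-d/\alpha}$.

Let $g=\int_0^Tp_t\,dt$. For a walk from $x$, the expected product of the times spent at $a$ and at $b$ up to time $T$ is at most $g(x,a)g(a,b)+g(x,b)g(b,a)$. By Cauchy–Schwarz, Lemma 2.3(a) and $d<2\alpha$,

$$EI^2\le4\Big(\sup_x\sum_ag(x,a)^2\Big)^2=4\Big(\sup_x\int_0^T\!\!\int_0^Tp_{s+t}(x,x)\,ds\,dt\Big)^2\le CT^{4-2d/\alpha}.$$

Thus $EI^2\le C_0(EI)^2$. Let $\sigma$ be the hitting time of $N\cup\{o\}$ by $X$.

*Case 1: $P(\sigma\le T)\ge1/(4C_0)$.* Then at least one of the events "$\gamma$ ends at $o$" and "$X$ visits $N$ by time $T$" has probability at least $1/(8C_0)$. For the first event we are done. For the second, Lemma 2.3(c) shows that the law of $Y_T$ dominates a constant multiple of the law of $X_0$. So $Y$ visits $N$ by time $2T$ with probability at least $c$.

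*Case 2: $P(\sigma\le T)<1/(4C_0)$.* By Cauchy–Schwarz, $E[I;\sigma\le T]\le EI/2$. Hence the pairs $(s,t)\in[0,T]^2$ with $X_s=Y_t$ and $s<\sigma$ have expected measure at least $EI/2$.

For such a pair, let $(\ell_0,\dots,\ell_q)$ be the loop-erasure of $X[0,s]$. Consider the continuations $X_{s+\cdot}$ and $Y_{t+\cdot}$, both stopped on $N\cup\{o\}$. Let $i$ be the least index such that the continuation of $Y$ visits $\ell_i$. Let $j$ be the corresponding index for $X$. Call the pair *good* if $i\le j$.

Given $X[0,s]$ and $Y[0,t]$, the two continuations are independent and have the same law. So the pair is good with conditional probability at least $1/2$. The measure $I'$ of the good pairs therefore satisfies $I'\le I$ and $EI'\ge EI/4$. It follows that $P(I'>0)\ge1/(16C_0)$.

The vertices $\ell_0,\dots,\ell_j$ survive in $\gamma$. Hence, on $\{I'>0\}$, the walk $Y$ visits a point of $\gamma\cap X[0,T]$.

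It remains to restrict the time of this visit. By Lemma 2.3(b), choose $M_1$ so that $X[0,T]\subset B_{M_1r}(y)$ except with probability $1/(64C_0)$. After any visit to this ball, $Y$ has probability at least $1/2$ of staying in $B_{2M_1r}(y)$ for a time $c(M_1r)^\alpha$.

By Lemma 2.3(a), the expected time that $Y$ spends in the larger ball after time $MT$ is at most $C(M_1r)^d(MT)^{1-d/\alpha}$. So $Y$ visits $B_{M_1r}(y)$ after time $MT$ with probability at most $CM_1^{d-\alpha}M^{1-d/\alpha}$. This is below $1/(64C_0)$ for large $M$. ∎

**Proposition 4.1.** For every finite $\Lambda\ni o$ and every $t\ge1$,

$$E\min\{|\mathfrak T|,t\}\le Ct^{\alpha/d}.$$

*Proof.* It suffices to prove

$$E\big[|\mathfrak T|e^{-h|\mathfrak T|}\big]\le Ch^{-\alpha/d}\qquad(0<h\le1).\tag{4.1}$$

Indeed, integrating over $h\in(0,1/t]$ gives $E[1-e^{-|\mathfrak T|/t}]\le Ct^{\alpha/d-1}$.

We use a ghost field, as in percolation [1]. Let $H$ be an independent Poisson process of intensity $h$ on $\Gamma$. Let $N$ be the union of $\Lambda^c$ and the forest paths from the points of $H\cap\Lambda$ to their roots. The left side of (4.1) equals $E[|\mathfrak T|;o\notin N]$.

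Given these paths, on $\{o\notin N\}$, Wilson's algorithm shows that $x\in\mathfrak T$ with probability

$$\frac{G_{N^c}(x,o)}{G_{N^c}(o,o)}\le J(o)\,G_{N^c}(o,x).$$

Sum over $x$. The left side of (4.1) is at most $J(o)E\sigma_N$, where $\sigma_N$ is the hitting time of $N$ by an independent walk $Y$ from $o$.

To bound $E\sigma_N$, write $H$ as a superposition of independent Poisson processes $H_i$, $i\ge1$, of intensities $h_i=h/(i(i+1))$. Put $r_i=h_i^{-1/d}\ge1$. We reveal $Y$ and part of $N$ in stages, starting from the revealed set $\Lambda^c$.

At stage $i$, let $y$ be the current position of $Y$. If $H_i$ has points in $B_{r_i}(y)$, choose one of them uniformly and reveal its forest path. In either case, run $Y$ for a further time $Mr_i^\alpha$. The stage *succeeds* if the new path ends at $o$, or if $Y$ visits the revealed set during the stage.

Given the earlier stages, $H_i$ has a point in the ball with probability at least $c$, and the chosen point is then uniform on the ball. By Lemma 4.1, each stage succeeds with conditional probability at least some $c'>0$ if no earlier stage has succeeded.

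Success at stage $i$ implies $\sigma_N\le M\sum_{j\le i}r_j^\alpha$; if the path ends at $o$, then $\sigma_N=0$. Therefore

$$E\sigma_N\le M\sum_{i\ge1}(1-c')^{i-1}\left(\frac{i(i+1)}h\right)^{\alpha/d}\le Ch^{-\alpha/d}.\qquad∎$$

## 5 Subsolutions: annealed and quenched estimates

We now return to random couplings. The first step shows that $\Delta$ and $\bar\Delta$ act almost identically on $\bar p_t$ when $t$ is large.

**Lemma 5.1.** Almost surely,

$$\int_1^\infty\|(\Delta-\bar\Delta)\bar p_t\|_1\,dt<\infty.$$

*Proof.* We claim that for some $\delta>0$,

$$\mathbb E\|(\Delta-\bar\Delta)\pi_\rho\|_1\le C\rho^{-\alpha-\delta}\qquad(\rho\ge1/2).\tag{5.1}$$

By translation invariance in law and Lemma 3.3, this gives $\mathbb E\|(\Delta-\bar\Delta)\bar p_t\|_1\le Ct^{-1-\delta/\alpha}$, which proves the lemma.

To prove (5.1) we may assume $\rho\ge1$. Write

$$(\Delta-\bar\Delta)\pi_\rho(y)=\sum_z(J-\bar J)(y,y+z)\big(\pi_\rho(y)-\pi_\rho(y+z)\big).$$

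Fix a small $\epsilon>0$ and split the sum into three parts.

- By (2.1) and (2.2), the terms with $\|z\|\le\rho^{1-\epsilon}$ have $\ell^1$ norm at most $C\rho^{-\alpha-\epsilon(\beta-\alpha)}$.
- The terms with $\|z\|>\rho^{1+\epsilon}$ have $\ell^1$ norm at most $C\rho^{-\alpha(1+\epsilon)}$.
- The remaining sum vanishes unless $y\in B_{2\rho^{1+\epsilon}}$. For fixed $y$ its terms are independent and centred, so its standard deviation is at most $C\rho^{-d}\rho^{-(1-\epsilon)(\alpha+d/2)}$. Its expected $\ell^1$ norm is therefore at most $C\rho^{-\alpha-d/2+\epsilon(\alpha+3d/2)}$.

For small $\epsilon$, all three exponents are below $-\alpha$. ∎

**Proposition 5.1.** There are deterministic constants $\theta>0$ and $A\ge1$, and for each $\varepsilon>0$ a deterministic $k_\varepsilon$, such that almost surely the following holds for all sufficiently large $r$. Suppose that

$$n\ge k_\varepsilon r^{d-\alpha}\ \text{ if }\alpha<d,\qquad n\ge(\log r)^{2/\kappa}\ \text{ if }\alpha=d.$$

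Then there is $v:\Gamma\to\{0,1,2,\dots\}$ such that:

1. $v$ is supported in $B_{Ar}$;
2. $v\ge\theta nr^{\alpha-d}$ on at least half of the sites of $B_r$;
3. $\|(\Delta v-n\delta_o)^+\|_1\le\varepsilon n$.

*Proof.* By Lemma 5.1, choose $m\ge1$ with $\int_m^\infty\|(\Delta-\bar\Delta)\bar p_t\|_1\,dt\le\varepsilon/4$.

A bounded function that annihilates $\Delta f$ for every finitely supported $f$ is harmonic, hence constant by Lemma 2.3(d). By the Hahn–Banach theorem, these functions $\Delta f$ are dense among the $\ell^1$ functions with sum zero. So there is a finitely supported $g_0$ with

$$\|\delta_o-\bar p_m-\Delta g_0\|_1\le\varepsilon/4.$$

Both $m$ and $g_0$ depend on $\varepsilon$ and on the couplings, but not on $r$ or $n$. Take $r$ so large that $r^\alpha\ge m$ and that $\operatorname{supp}g_0$ is contained in $B_r$ and has at most $|B_r|/2$ points.

Put $T=2r^\alpha$ and

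$$g=g_0+\int_m^T\bar p_t\,dt.$$

Since $\bar\Delta\int_m^T\bar p_t\,dt=\bar p_m-\bar p_T$, we have

$$\Delta g=\delta_o-\bar p_T+D,\qquad\|D\|_1\le\varepsilon/2.\tag{5.2}$$

By Lemma 2.3(c), there is a deterministic $\theta>0$ such that $g\ge3\theta r^{\alpha-d}$ on $B_r\setminus\operatorname{supp}g_0$. By (2.6) and $d<2\alpha$,

$$g(y)\le Cr^{2\alpha-d}\|y\|^{-\alpha}\le\theta r^{\alpha-d}\qquad\text{for }\|y\|>Ar,$$

where $A$ is a large deterministic constant.

Define $w=n(g-\theta r^{\alpha-d})^+$. This function is supported in $B_{Ar}$, and it is at least $2\theta nr^{\alpha-d}$ on half of $B_r$. At a point where $w>0$ we have $\Delta w\le n\Delta g$. At a point where $w=0$ we have $\Delta w\le0$. Thus (5.2) gives

$$\Delta w\le n\delta_o+n|D|.$$

The rounding cost satisfies

$$[w]\le[ng]\le C|\operatorname{supp}g_0|+\left[n\int_m^T\bar p_t\,dt\right].$$

By Proposition 3.1, this is at most $\varepsilon n/(4K)$ if $k_\varepsilon$ and $r$ are large. We also take them large enough that $\theta nr^{\alpha-d}\ge1$.

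By Lemma 3.2, there is a value of $U$ for which $v=\lfloor w+U\rfloor$ satisfies $\|\Delta(v-w)\|_1\le\varepsilon n/2$. This $v$ has all three properties. ∎

## 6 Toppling probabilities and avalanche sizes

### 6.1 Toppling probabilities

**Theorem 6.1.** Let $d/2<\alpha<d$. There are deterministic constants $c,C>0$ and an almost surely finite random variable $r_0$ such that, whenever $\|x\|\ge r_0$ and $\Lambda\supset B_{2\|x\|}$ is finite,

$$c\|x\|^{\alpha-d}\le\mu_\Lambda(x\in Av)\le C\|x\|^{\alpha-d}.$$

*Proof.* The upper bound follows from (2.5) and (2.7).

For the lower bound, put $R=\|x\|$ and $r=R/(2A)$. We will choose $\varepsilon$ small and then $k_0\ge k_\varepsilon$ large, both deterministic. Let $n=\lceil k_0r^{d-\alpha}\rceil$ and $k=nr^{\alpha-d}$.

For large $R$, let $v_1$ be given by Proposition 5.1. It is supported in $B_{R/2}$, and hence so is $e_1=(\Delta v_1-n\delta_o)^+$. By (2.7),

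$$G_\Lambda e_1(x)\le CR^{\alpha-d}\varepsilon n\le C\varepsilon k.\tag{6.1}$$

The ball $B=B_{R/4}(x)$ lies in $\Lambda$ and is disjoint from $B_{R/2}$. For $y\in B$, property 2 gives

$$\Delta v_1(y)=-\sum_zJ(y,z)v_1(z)\le-c_1kR^{-\alpha}.$$

We use this surplus to place a bump at $x$. Let $w_2=c_2k\,\phi_{R/8}(\cdot-x)$, which is supported in $B$. By (2.3) we can fix $c_2>0$ so that $|\Delta w_2|\le c_1kR^{-\alpha}$. Put

$$v_2=\lfloor w_2+U\rfloor,\qquad e_2=|\Delta(v_2-w_2)|\mathbf 1_B.$$

Outside $B$ we have $\Delta v_2\le0$. Inside $B$ we have $\Delta v_1+\Delta w_2\le0$. Hence $v=v_1+v_2$ satisfies

$$\Delta v\le n\delta_o+e_1+e_2.$$

By (2.2) and (2.3), $\mathsf Dw_2\le Ck^{\alpha/\beta}R^{-\alpha}$. By (2.7), $\sum_{y\in B}G_\Lambda(x,y)\le CR^\alpha$. So Lemma 3.2 provides a value of $U$ with

$$G_\Lambda e_2(x)\le Ck^{\alpha/\beta}.\tag{6.2}$$

Finally, $v(x)\ge c_2k-1$. The constants in this bound and in (6.1) and (6.2) do not depend on $\varepsilon$ or $k_0$. Since $\alpha<\beta$, we can choose $\varepsilon$ and then $k_0$ so that $G_\Lambda(e_1+e_2)(x)\le v(x)/2$. Lemma 3.1 gives

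$$\mu_\Lambda(x\in Av)\ge\frac1{2n}\ge cR^{\alpha-d}.\qquad∎$$

### 6.2 Avalanche sizes

**Theorem 6.2.** Let $d/2<\alpha<d$. There are deterministic constants $c,C>0$ with the following properties.

1. For all admissible couplings, all finite $\Lambda\ni o$ and all $t\ge1$,
$$\mu_\Lambda(|Av|\ge t)\le\mu_\Lambda(S\ge t)\le Ct^{-(1-\alpha/d)}.$$
2. For almost every realization of the couplings there is $t_0<\infty$ such that, for all $t\ge t_0$ and all finite $\Lambda\supset B_{Ct^{1/d}}$,
$$\mu_\Lambda(|Av|\ge t)\ge ct^{-(1-\alpha/d)}.$$

*Proof.* We have $\min\{S,t\}\le\sum_i\min\{|W_i|,t\}$. By Lemma 2.2, (2.7) and Proposition 4.1,

$$\int\min\{S,t\}\,d\mu_\Lambda\le G_\Lambda(o,o)\,E\min\{|\mathfrak T|,t\}\le C_1t^{\alpha/d}.\tag{6.3}$$

This proves 1.

For large $r$ and $\Lambda\supset B_{2r}$, summing Theorem 6.1 over $x\in B_r$ with $\|x\|\ge r_0$ gives

$$\int|Av\cap B_r|\,d\mu_\Lambda\ge c_3r^\alpha,$$

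where $c_3>0$ is deterministic. On the other hand,

$$|Av\cap B_r|\le\min\{S,t\}+|B_r|\,\mathbf 1\{|Av|\ge t\}.$$

Choose $r=(2C_1/c_3)^{1/\alpha}t^{1/d}$, so that the right side of (6.3) equals $c_3r^\alpha/2$. Then

$$\mu_\Lambda(|Av|\ge t)\ge\frac{c_3r^\alpha}{2|B_r|}\ge ct^{\alpha/d-1}.\qquad∎$$

For $\Lambda=B_R$ the two bounds match up to sizes of order $|\Lambda|$. In particular, an avalanche covers a fixed small fraction of the system with probability of order $R^{\alpha-d}$.

The tail exponent $1-\alpha/d$ tends to zero as $\alpha\uparrow d$. At the endpoint, the probability of a nearly system-wide avalanche decays more slowly than any power.

**Theorem 6.3.** On the hierarchical lattice with $\alpha=d$, there is $b<\infty$ such that almost surely, for all large $R$ and $\Lambda=B_R$,

$$\mu_\Lambda\big(|Av|\ge|\Lambda|(\log R)^{-b}\big)\ge(\log R)^{-b}.$$

*Proof.* Apply Proposition 5.1 with $r=R/A$ and $n=\lceil(\log r)^{2/\kappa}\rceil$, and put $e=(\Delta v-n\delta_o)^+$.

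From every site of $\Lambda$ the walk jumps to the sink at rate at least $cR^{-d}$. So $\sum_xG_\Lambda(x,y)\le CR^d$ for all $y$, and $\|G_\Lambda e\|_1\le C\varepsilon nR^d$.

Sum Lemma 3.1 over the sites of $B_r$ where $v\ge\theta n$. For a small fixed $\varepsilon$ this gives

$$\int|Av|\,d\mu_\Lambda\ge\frac1n\left(\frac{|B_r|}2-\frac{C\varepsilon R^d}{\theta}\right)\ge\frac{c|\Lambda|}{n}.$$

Since $|Av|\le|\Lambda|$, the event $\{|Av|\ge c|\Lambda|/(2n)\}$ has probability at least $c/(2n)$. Any $b>2/\kappa$ works. ∎

**Remark 6.1.** The condition $\alpha<\beta$ says that the total coupling between a ball of radius $r$ and its complement has the order $r^{d-\alpha}$ of the ball's capacity. This is what makes rounding cheap.

On $\mathbb Z^d$ the condition means $\alpha<1$, which is compatible with $d<2\alpha$ only for $d=1$. For the nearest-neighbour model on $\mathbb Z^3$, the cut has order $r^2$ and the capacity has order $r$, so the rounding error dominates. We therefore do not prove $\tau=4/3$ on $\mathbb Z^3$, and Theorem 6.3 makes no claim about $\mathbb Z^2$.

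A natural next question is whether $\tau=2-\alpha/d$ also holds on $\mathbb Z^2$ and $\mathbb Z^3$ for $d/2<\alpha<2$. This would require cancellations between the positive and negative parts of the rounding error, which Lemma 3.1 does not use.

## 7 Appendix: Proof of the random walk estimates

We prove Lemma 2.3.

**(a)** We use Nash's argument. Let $f=p_t(x,\cdot)$ and $Q(t)=\|f\|_2^2=p_{2t}(x,x)$, so that $Q'=-2\langle f,\Delta f\rangle$. For every $r>0$,

$$\|f-\pi_r*f\|_2^2\le\frac1{|B_r|}\sum_y\sum_{z\in B_r}\big(f(y)-f(y+z)\big)^2\le Cr^\alpha\langle f,\Delta f\rangle.$$

Also $\|\pi_r*f\|_2^2\le1/|B_r|\le Cr^{-d}$. Thus $Q\le C(r^\alpha|Q'|+r^{-d})$.

Choosing $r$ with $Cr^{-d}=Q/2$ gives $Q'\le-cQ^{1+\alpha/d}$, and so $Q(t)\le Ct^{-d/\alpha}$. The off-diagonal bound follows by Cauchy–Schwarz.

**(b)** The function $\phi_{R/2}(\cdot-x)$ equals $1$ at $x$ and vanishes outside $B_R(x)$. Apply Dynkin's formula at the minimum of $t$ and the exit time, and use (2.3).

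**(c)** Let $B=B_{Mt^{1/\alpha}}(x)$. By (b), choose $M\ge2$ so that, for all couplings admissible with constant $2K$, walks from $x$ and from $y$ each stay in $B$ up to time $t$ with probability at least $1/2$.

Subtract $\omega=(2K)^{-1}(2Mt^{1/\alpha})^{-d-\alpha}$ from every coupling between distinct sites of $B$. The new couplings are admissible with constant $2K$. Let $\Delta'$ be their Laplacian and $p'$ their transition kernel. Then

$$-\Delta f=-\Delta'f-\omega|B|\mathbf 1_Bf+\omega\mathbf 1_B\sum_{z\in B}f(z).$$

Keep the first-order term of Duhamel's expansion in the last operator. All its terms are nonnegative, so

$$p_t(x,y)\ge e^{-\omega|B|t}\,\omega\int_0^tp'_s(x,B)\,p'_{t-s}(y,B)\,ds\ge ct^{-d/\alpha},$$

where we used $\omega|B|t\le C$.

**(d)** If $h$ is bounded and harmonic, then $h=p_th$. By (c), for all $x,x'$ and $r\ge1$,

$$h(x)-\inf h\ge c\,\pi_r*(h-\inf h)(x),\qquad\sup h-h(x')\ge c\,\pi_r*(\sup h-h)(x').$$

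By (2.1), $\pi_r*h(x)-\pi_r*h(x')\to0$ as $r\to\infty$. Adding the two inequalities and passing to the limit gives

$$\big(h(x)-\inf h\big)+\big(\sup h-h(x')\big)\ge c(\sup h-\inf h).$$

The left side can be made arbitrarily small, so $h$ is constant. ∎
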